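# André Polynomials of Convex Polytopes; a Negative Answer to the Brenti–Welker Question

Claude

*Autonomous unpublished manuscript*

*Key words and phrases.* André permutations, Entringer numbers, Eulerian polynomials, cd-index, barycentric subdivision, real zeros, log-concavity, neighborly cubical polytopes.

*Mathematics Subject Classifications.* 05A15, 05A20, 05E45, 52B05.

**Abstract.** The descent polynomial of the André permutations is the instance, for the simplex, of a polynomial attached to every convex polytope. Brenti and Welker asked in 2008 whether all those polynomials have only real zeros or, equivalently, whether the barycentric subdivision of every polytope has a real-rooted $h$-polynomial. We show that the answer is negative in every dimension $d\ge 56$. In large dimension even log-concavity fails, at any prescribed position $k\ge2$ and by an exponentially large factor.

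1. Introduction
2. The multichain calculus
3. Pyramids over polygons and weighted André permutations
4. Neighborly cubical polytopes
5. The gluing construction
6. The proof of Theorem 1.1
7. The proof of Theorem 1.2

## 1. Introduction

The tangent and secant numbers count the alternating permutations [An1881]. They also count a second family, the *André permutations*, which Foata and Schützenberger [FSch73] used to expand the Eulerian polynomials with positive coefficients. Foata and Han [FH16] showed that several statistics on that family, among them the last letter, are distributed according to the Entringer numbers.

These facts have a geometric meaning. André permutations encode the chains of faces of a simplex [Pu93]. Once sorted by their last letters, they encode the chains of faces of every simplicial polytope [St94, He96]. It is natural to ask how much of their calculus survives for an arbitrary polytope. Symmetry survives [BK91], and so does positivity [St94]. The third classical property, the reality of the zeros, is the subject of a question of Brenti and Welker [BW08].

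Our first purpose is to answer that question in the negative. Our second purpose is to show that log-concavity, the usual weak substitute for real-rootedness, fails as well.

1.1. *André permutations.* A word with distinct integer letters is an *André permutation of the second kind* if it has at most one letter, or if it factors as $v\,x\,v'$, where $x$ is its least letter, both $v$ and $v'$ are André permutations of the second kind, and the least letter of $vv'$ lies in $v'$. Let $\mathrm{And}^{II}_n$ be the set of those words on $\{1,\dots,n\}$. With "des" the number of descents, put
$$D_n(s):=\sum_{w\in \mathrm{And}^{II}_n}s^{\mathrm{des}\,w}.$$
Thus $D_3=1+s$, $D_4=1+4s$ and $D_5=1+11s+4s^2$. By [FSch73], the Eulerian polynomials satisfy
$$A_n(t):=(1-t)^{n+1}\sum_{m\ge1}m^nt^{m-1}=(1+t)^{n-1}D_n\Big(\frac{2t}{(1+t)^2}\Big).\tag{1.1}$$
Frobenius [Fr1910] proved that the zeros of $A_n$ are real, and the same property of $D_n$ follows.

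1.2. *The André polynomial of a polytope.* Let $P$ be a convex polytope of dimension $d$. The word *face* will mean a nonempty proper face. The *face lattice* $L(P)$ consists of the faces together with $\emptyset$ and $P$. Let $c_k(P)$ be the number of chains of $k$ faces, with $c_0(P):=1$, and put
$$C_P(x):=\sum_{k=0}^dc_k(P)\,x^k,\qquad A_P(t):=\sum_{k=0}^dc_k(P)\,t^k(1-t)^{d-k}.\tag{1.2}$$
These are the $f$-polynomial and the $h$-polynomial of the barycentric subdivision of the boundary of $P$. As $A_P$ is palindromic, there is a unique polynomial $D_P$ such that
$$A_P(t)=(1+t)^d\,D_P\Big(\frac{2t}{(1+t)^2}\Big).\tag{1.3}$$
We call $D_P$ the *André polynomial* of $P$. It is obtained from the cd-index of $P$ by the substitution $\mathbf c=1$, $\mathbf d=s$ (see [MN12, §4]). Its coefficients are therefore nonnegative [St94]. The coefficients of $D_P(2s)$ form the $\gamma$-vector of the barycentric subdivision. For the $d$-simplex we have $A_P=A_{d+1}$ and $D_P=D_{d+1}$.

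1.3. *Simplicial polytopes and the Entringer numbers.* Let $\mathbf Lw$ be the last letter of $w$. For a simplicial $d$-polytope with $h$-vector $(h_0,\dots,h_d)$, the results of Stanley [St94] and Hetyei [He96] give
$$D_P(s)=\sum_{w\in\mathrm{And}^{II}_{d+1}}h_{d+1-\mathbf Lw}\;s^{\mathrm{des}\,w}.\tag{1.4}$$
By [FH16, Theorem 1.1 (iii)], the coefficient of $h_i$ in $D_P(1)$ is the Entringer number $E_{d+1}(i+1)$. Brenti and Welker [BW08] proved that the polynomials (1.4) have only real zeros, and then asked the following.

*Question.* Does $A_P$, or equivalently $C_P$ or $D_P$, have only real zeros for every convex polytope $P$?

1.4. *Earlier work.* The answer is affirmative for simplicial and for simple polytopes [BW08], and for cubical polytopes [At21]. It is affirmative for all polytopes of dimension $d\le5$, by Gal's theorem on flag spheres of dimension at most four [Ga05]. The property is preserved by taking pyramids and prisms [AK23], and an approach through shellings was developed in [HS22]. Gal [Ga05] also found flag spheres of dimension five whose $h$-polynomials have non-real zeros, but his construction does not provide barycentric subdivisions of polytopes. To our knowledge, no polytope was known for which real-rootedness, or log-concavity, fails.

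A second extension of the Eulerian polynomials is the *Chow polynomial* of the face lattice,
$$H_P(x):=\sum\ \prod_{i=1}^m\big(x+x^2+\dots+x^{g_i-1}\big).\tag{1.5}$$
The sum runs over all chains $\emptyset=F_0\subset F_1\subset\dots\subset F_m$ in $L(P)$ with $m\ge0$, and $g_i:=\dim F_i-\dim F_{i-1}$, where $\dim\emptyset=-1$. Ferroni, Matherne and Vecchi [FMV24] conjectured that the Chow polynomial of every Cohen–Macaulay poset has only real zeros.

1.5. *The results.*

**Theorem 1.1.** *For every $d\ge56$ there is a convex polytope $P$ of dimension $d$ such that each of the polynomials $A_P$, $C_P$, $D_P$ has non-real zeros.*

**Theorem 1.2.** *Let $k\ge2$ and*
$$\theta_k:=\frac{1-1/(4(k+1)^2)}{1-1/(4k^2)}>1 .$$
*For every sufficiently large $d$ there is a convex polytope $P$ of dimension $d$ such that the coefficient sequence $(v_j)$ of each of the four polynomials $A_P$, $C_P$, $D_P$, $H_P$ satisfies*
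$$v_{k-1}\,v_{k+1}>\frac1{11}\,\theta_k^{\lfloor d/2\rfloor-1}\,v_k^2>0.$$

In particular, the $f$-vector, the $h$-vector and the $\gamma$-vector of the barycentric subdivision of a polytope need not be log-concave. Face lattices are Gorenstein\* and Cohen–Macaulay, so the corresponding statements fail for those classes of lattices too, and so does the conjecture of [FMV24]. The Question remains undecided here for $6\le d\le55$.

1.6. *The method.* Both theorems use the same polytopes. They are obtained by gluing an iterated pyramid over a polygon (Section 3) to a neighborly cubical polytope of Joswig and Ziegler [JZ00] (Section 4). Each piece has the property in question, by [AK23] and [At21].

Let $r$ be about $d/2$. Up to a common scaling in each row, and up to bounded factors, the numbers of chains in the two pieces behave as follows.

| | $c_1$ | $c_2$ | $c_3$ |
|---|---|---|---|
| iterated pyramid | $4^r$ | $9^r$ | $16^r$ |
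| neighborly cubical polytope | $3^r$ | $15^r$ | $35^r$ |

Scale the pieces so that they contribute equally to $c_2$. The first piece then governs $c_1$ and the second governs $c_3$. Log-concavity breaks down because
$$\frac{35}{15}>\frac94 .$$

Gluing polytopes of very different shapes in order to spoil the regularity of face numbers is an old device, used by Björner for the unimodality conjecture [Bj81] (see also [Zi95, §8.6]). Gal's examples likewise add a large multiple of one polynomial to another. What is new is the choice of the two pieces and the comparison of their growth rates. Apart from standard facts on polytopes, the proofs use only the existence theorem of [JZ00], recalled in Section 4.

## 2. The multichain calculus

For $\mu\ge1$ let $z_P(\mu)$ be the number of multichains $F_1\subseteq\dots\subseteq F_\mu$ of faces of $P$. Sorting them by their underlying chains gives
$$z_P(\mu)=\sum_{k=1}^dc_k(P)\binom{\mu-1}{k-1},$$
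a polynomial in $\mu$ of degree $d-1$. Hence
$$1+\sum_{\mu\ge1}z_P(\mu)\,t^\mu=\sum_{k=0}^dc_k(P)\Big(\frac t{1-t}\Big)^k=\frac{A_P(t)}{(1-t)^d}.\tag{2.1}$$

For $m\ge1$ let $Z_P(m)$ be the number of multichains of $m-1$ elements of $L(P)$. Such a multichain consists of some copies of $\emptyset$, then a multichain of faces, then some copies of $P$. Therefore
$$\sum_{m\ge1}Z_P(m)\,t^{m-1}=\frac{A_P(t)}{(1-t)^{d+2}}.\tag{2.2}$$
The face lattice of the pyramid $\mathrm{Pyr}\,P$ is the product of $L(P)$ with a two-element chain, so that
$$Z_{\mathrm{Pyr}\,P}(m)=m\,Z_P(m).\tag{2.3}$$

**Lemma 2.1.** *If $A_P$ has a non-real zero $t_0$ with $|t_0|<1$, then $C_P$ and $D_P$ have non-real zeros.*

*Proof.* By (1.2), the non-real number $t_0/(1-t_0)$ is a zero of $C_P$. By (1.3), the number $s_0:=2t_0/(1+t_0)^2$ is a zero of $D_P$. Now $2/s_0=t_0+t_0^{-1}+2$, and its imaginary part $(1-|t_0|^{-2})\,\mathrm{Im}\,t_0$ is nonzero. ∎

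## 3. Pyramids over polygons and weighted André permutations

Fix $d\ge2$. For $N\ge3$ let $Q_N$ be the $(d-2)$-fold pyramid over an $N$-gon. It has dimension $d$. An edge of the polygon and the $d-2$ apices span a facet of $Q_N$ that is a simplex. Put
$$\zeta(m):=m^{d-1}(m^2-1),\qquad q(t):=(1-t)^{d+2}\sum_{m\ge2}\zeta(m)\,t^{m-1}.\tag{3.1}$$
By (1.1), $q$ is the polynomial $A_{d+1}(t)-(1-t)^2A_{d-1}(t)$.

**Proposition 3.1.** *We have*
$$Z_{Q_N}(m)=m^{d-1}+\frac N3\,\zeta(m),\qquad A_{Q_N}(t)=(1-t)^2A_{d-1}(t)+\frac N3\,q(t).$$

*Proof.* An $N$-gon has $c_1=c_2=2N$. The value of $Z(m)$ for it is thus
$$m+2N\binom m2+2N\binom m3=m+\frac N3\,(m^3-m).$$
Apply (2.3) $d-2$ times, and then (2.2). ∎

The next statement is not needed for the proofs of the theorems. It shows that this first piece is still described by André permutations.

**Proposition 3.2.** *Give a permutation of $\mathrm{And}^{II}_{d+1}$ the weight $N-2$ if the letter $3$ is to the left of the letter $1$, and the weight $1$ otherwise. Then $D_{Q_N}(s)$ is the weighted generating polynomial of $\mathrm{And}^{II}_{d+1}$ by descents.*

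*Proof.* For $d=2$ the permutations are $123$ and $312$, and $D_{Q_N}=1+(N-2)s$.

For a $d$-polytope $P$, relations (2.2) and (2.3) give
$$A_{\mathrm{Pyr}\,P}=(1+(d+1)t)\,A_P+t(1-t)\,A_P'.$$
Under (1.3) this becomes the linear rule
$$s^k\mapsto(k+1)\,s^k+(d-2k)\,s^{k+1}.$$

Now represent a permutation by its increasing binary tree. It is an André permutation of the second kind exactly when each node with a left child also has a right child, bearing a smaller label than the left one. Its descents correspond to the nodes with a left child. If there are $d+1$ letters and $k$ descents, the tree has $k+1$ leaves and $d-2k$ nodes with a single child.

Every element of $\mathrm{And}^{II}_{d+2}$ arises exactly once by attaching the letter $d+2$ to such a tree. It is attached either as the right child of a leaf, which creates no descent, or as the left child of a node with a single child, which creates one. This is the same rule as above, and the weight is unaffected. ∎

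*Example.* For $d=4$, the letter $3$ precedes $1$ in the six permutations
$$34512,\quad 34125,\quad 35124,\quad 31245,\quad 53412,\quad 31524.$$
Hence $D_{Q_N}(s)=1+11s+4s^2+(N-3)(4s+2s^2)$, in agreement with $q(t)=24t+72t^2+24t^3$.

## 4. Neighborly cubical polytopes

From now on $d\ge4$, and
$$r:=\lfloor d/2\rfloor-1,\qquad e:=d-1-2r\in\{1,2\}.$$
A polytope is *cubical* if all its faces are combinatorial cubes. We use the following result.

**Theorem 4.1** (Joswig and Ziegler [JZ00]). *For every $n\ge d$ there is a cubical polytope $K_n$ of dimension $d$ whose $r$-skeleton is combinatorially equivalent to that of the $n$-cube.*

Write $f_j$ for the number of $j$-dimensional faces of $K_n$. Thus
$$f_j=2^{n-j}\binom nj\qquad(0\le j\le r).\tag{4.1}$$
Put $\kappa_n:=2^{e-r}f_r$, which tends to infinity with $n$, and define
$$\pi(\mu):=\mu^e(4\mu^2-1)^r,\qquad p(t):=(1-t)^d\sum_{\mu\ge1}\pi(\mu)\,t^\mu.\tag{4.2}$$
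Since $\pi$ is a polynomial of degree $d-1$, the function $p$ is a polynomial.

**Proposition 4.2.** *Let $d$ be fixed and $n\to\infty$. Then, coefficientwise,*
$$z_{K_n}/\kappa_n\to\pi,\qquad A_{K_n}/\kappa_n\to p .$$

*Proof.* Let $f(x):=\sum_{j=0}^{d-1}f_jx^j$. Consider a multichain $F_1\subseteq\dots\subseteq F_\mu$ whose top $F_\mu$ is a given $j$-cube. Each of the $j$ coordinates is either free already in $F_1$, or is fixed at one of two values until it becomes free at one of the steps $2,\dots,\mu$. There are thus $(2\mu-1)^j$ such multichains, and
$$z_{K_n}(\mu)=f(2\mu-1).\tag{4.3}$$

Next we recall the cubical Dehn–Sommerville relations. For each face $G$, Euler's relation in the interval $[G,K_n]$ reads
$$\sum_{F\supseteq G}(-1)^{\dim F}=(-1)^{d-1},$$
the sum being over faces $F$. Multiply by $x^{\dim G}$ and sum over $G$. The faces of a $j$-cube, the cube itself included, have generating polynomial $(2+x)^j$. We obtain
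$$f(-2-x)=(-1)^{d-1}f(x).$$
So $f$ is an odd function of $x+1$ when $d$ is even, and an even function of $x+1$ when $d$ is odd. Moreover $f(-1)=1-(-1)^d$, again by Euler's relation. As $f$ has degree $2r+e$, there are numbers $a_0,\dots,a_r$ such that
$$f(x)=1-(-1)^d+(x+1)^e\sum_{j=0}^ra_j\,\big(x(x+2)\big)^j.\tag{4.4}$$

For $j\le r$, the coefficient of $x^j$ in the last term of (4.4) is $2^ja_j$ plus a linear combination of $a_0,\dots,a_{j-1}$, with coefficients depending only on $d$. By (4.1) we have $f_j/f_r\to0$ for $j<r$. Solving the triangular system gives $a_j/f_r\to0$ for $j<r$, and $a_r/f_r\to2^{-r}$.

Substituting $x=2\mu-1$ in (4.4), and using (4.3), we get
$$z_{K_n}(\mu)/f_r\to2^{-r}(2\mu)^e(4\mu^2-1)^r .$$
This is the first assertion. The second follows from (2.1), since $A_P-(1-t)^d$ is a linear function of the polynomial $z_P$. ∎

*Example.* For $d=4$ we have $\pi(\mu)=\mu(4\mu^2-1)$ and $p(t)=3t+18t^2+3t^3$.

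## 5. The gluing construction

Two standard operations on $d$-polytopes will be used (see [Zi95, Example 8.41] and [RG96, §3.2]).

*Stacking* on a facet $F$ means taking the convex hull with a point that lies beyond $F$ and beneath all other facets. This removes $F$. It adds the new vertex, and the pyramid over each face of $F$.

If two $d$-polytopes each have a simplex facet, they have a *connected sum*. This is a convex $d$-polytope whose boundary complex is obtained by identifying the two simplices and deleting the resulting facet.

Call *inventory* of a polytope the list of the combinatorial types of its faces, with multiplicities.

**Lemma 5.1.** *For all $n\ge d$ and $N\ge3$ there is a $d$-polytope $P(n,N)$ whose inventory is the union of those of $K_n$ and $Q_N$, up to adding and removing two finite lists that depend only on $d$.*

*Proof.* Let $G_j$ be the $j$-fold pyramid over the cube of dimension $d-1-j$. The facets of $K_n$ are of type $G_0$. For $j\le d-3$, the polytope $G_j$ has a facet that is the $j$-fold pyramid over the cube of dimension $d-2-j$. Stacking on a facet of type $G_j$ therefore creates a facet of type $G_{j+1}$.

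After $d-2$ stackings we reach a facet of type $G_{d-2}$, which is a simplex. The changes made to the inventory depend only on the types $G_0,\dots,G_{d-3}$.

Let $P(n,N)$ be the connected sum of the resulting polytope with $Q_N$. This last step removes from the union of the two inventories two $(d-1)$-simplices, and one copy of each face of a $(d-1)$-simplex. ∎

The number of chains with a given top face and prescribed dimensions depends only on the combinatorial type of that face. So if $b$ counts the nonempty chains of faces whose dimensions obey any given condition, then
$$b(P(n,N))=b(K_n)+b(Q_N)+\text{a constant independent of }n\text{ and }N.\tag{5.1}$$

For $\lambda>0$ and large $n$ define
$$P_n^\lambda:=P\big(n,\lceil3\lambda\kappa_n\rceil\big).$$

**Proposition 5.2.** *Let $d$ and $\lambda>0$ be fixed and $n\to\infty$. Then, coefficientwise,*
$$A_{P_n^\lambda}(t)/\kappa_n\to p(t)+\lambda\,q(t).$$

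*Proof.* By (1.2) and (5.1), the polynomial $A_{P(n,N)}-A_{K_n}-A_{Q_N}$ does not depend on $n$ or $N$. Divide by $\kappa_n$ and apply Propositions 3.1 and 4.2. ∎

## 6. The proof of Theorem 1.1

Let $d\ge56$, so that $r\ge27$. Both $p$ and $q$ vanish at $0$. Write $p(t)=t\,\tilde p(t)$ and $q(t)=t\,\tilde q(t)$. For $0\le y<1$,
$$\tilde p(-y)=(1+y)^d\sum_{\mu\ge1}\pi(\mu)(-y)^{\mu-1},\qquad
\tilde q(-y)=(1+y)^{d+2}\sum_{m\ge2}\zeta(m)(-y)^{m-2}.\tag{6.1}$$
Each of $\pi$ and $\zeta$ is a product of increasing linear functions, positive in the range of summation. Hence the ratios $\rho_\mu:=\pi(\mu+1)/\pi(\mu)$ and $\zeta(m+1)/\zeta(m)$ are strictly decreasing. Put
$$\tau:=\frac{\zeta(2)}{\zeta(3)}=\frac38\Big(\frac23\Big)^{e}\Big(\frac49\Big)^r<1 .$$
We shall show that on $[-\tau,0]$ the polynomial $\tilde q$ has no zero, while $\tilde p$ changes sign at least twice.

6.1. *The sign of $\tilde q$.*

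**Lemma 6.1.** *We have $\tilde q(-y)>0$ for $0\le y\le\tau$.*

*Proof.* The value at $y=0$ is $\zeta(2)>0$. For $0<y\le\tau$, group the terms of the second series in (6.1) in pairs:
$$\big(\zeta(2)-y\zeta(3)\big)+y^2\big(\zeta(4)-y\zeta(5)\big)+\cdots$$
The first pair is nonnegative and all the others are positive. ∎

6.2. *The sign of $\tilde p$.* From (4.2),
$$\rho_1=2^e\,5^r,\qquad\rho_2=\Big(\frac32\Big)^e\Big(\frac73\Big)^r,\qquad\rho_3=\Big(\frac43\Big)^e\Big(\frac95\Big)^r.$$
Consequently
$$\tau\rho_1\ge\frac12\Big(\frac{20}9\Big)^r>2,\qquad
\tau\rho_2=\frac38\Big(\frac{28}{27}\Big)^r,\qquad
\tau\rho_3\le\frac13\Big(\frac45\Big)^r<1.\tag{6.2}$$

**Lemma 6.2.** *For $r\ge27$ we have $\tau\rho_2\,(1-\tau\rho_3)>1$.*

*Proof.* The lower bound $\frac38(28/27)^r\big(1-\frac13(4/5)^r\big)$ given by (6.2) increases with $r$, so we may take $r=27$. The first eight terms of the binomial expansion give
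$$\Big(1+\frac1{27}\Big)^{27}>2+0.48148+0.14860+0.03302+0.00562+0.00076+0.00008>2.6695 .$$
Also $(4/5)^{27}<0.135^3<0.0025$. The bound therefore exceeds
$$\tfrac38\times2.6695\times0.9991>1.0001 .\qquad∎$$

**Lemma 6.3.** *Let $y_1:=2/\rho_1$. Then $0<y_1<\tau$, and*
$$\tilde p(0)>0,\qquad\tilde p(-y_1)<0,\qquad\tilde p(-\tau)>0.$$

*Proof.* The inequality $y_1<\tau$ is part of (6.2), and $\tilde p(0)=\pi(1)>0$.

Let $S(y)$ be the sum of the first series in (6.1). For $0<y\le\tau$ and $\mu\ge3$ we have $y\rho_\mu\le\tau\rho_3<1$. The terms of the series thus decrease in absolute value from the third one on, and
$$\pi(1)-y\pi(2)+y^2\pi(3)-y^3\pi(4)\ \le\ S(y)\ \le\ \pi(1)-y\pi(2)+y^2\pi(3).$$
Since $\rho_1/\rho_2>(15/7)^r>4$, the upper bound gives
$$S(y_1)\le\pi(1)\Big(1-2+\frac{4\rho_2}{\rho_1}\Big)<0 .$$
The lower bound and Lemma 6.2 give
$$S(\tau)>\tau\,\pi(2)\,\big(\tau\rho_2(1-\tau\rho_3)-1\big)>0 .\qquad∎$$

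6.3. *The collision of two zeros.* By Lemma 6.1 the function
$$R(y):=-\,\tilde p(-y)/\tilde q(-y)$$
is continuous on $[0,\tau]$. By Lemma 6.3 it is negative at both endpoints and positive at $y_1$. Its maximum $\lambda_0$ is therefore positive, and is attained at some $y_0$ with $0<y_0<\tau$.

Choose an open disc $\Omega$ centered at $-y_0$ whose real diameter is contained in $(-\tau,0)$. It lies inside the unit disc. The polynomial $\tilde p+\lambda_0\tilde q$ vanishes at $-y_0$. It is not identically zero, since it is positive at $0$. By Hurwitz's theorem, $\tilde p+\lambda\tilde q$ has a zero in $\Omega$ for every $\lambda$ close enough to $\lambda_0$.

Fix such a $\lambda$ with $\lambda>\lambda_0$. For $0\le y\le\tau$,
$$\tilde p(-y)+\lambda\tilde q(-y)=\tilde q(-y)\,\big(\lambda-R(y)\big)>0 .$$
Hence the zero lying in $\Omega$ is not real. So the nonzero polynomial $p+\lambda q$ has a non-real zero of modulus less than $1$.

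By Proposition 5.2 and a second application of Hurwitz's theorem, the same is true of $A_{P_n^\lambda}$ for all large $n$. Lemma 2.1 transfers the conclusion to $C_{P_n^\lambda}$ and $D_{P_n^\lambda}$. This proves Theorem 1.1. ∎

## 7. The proof of Theorem 1.2

Fix $k\ge2$. In this section $j$ ranges over $1,\dots,k+1$, and $o(1)$ denotes a quantity that tends to $0$ as $d\to\infty$, uniformly in $\lambda>0$. For each $d$ and $\lambda$, the limit in $n$ is taken first. Put
$$M_j:=\pi(j)+\lambda\,\zeta(j+1).$$
For $1\le i<j$, both $\pi(i)/\pi(j)$ and $\zeta(i+1)/\zeta(j+1)$ are exponentially small in $d$. Hence so is $M_i/M_j$, uniformly in $\lambda$.

**Proposition 7.1.** *Let $P=P_n^\lambda$, and let $v_j$ be the coefficient of degree $j$ in any one of $A_P(t)$, $C_P(x)$, $D_P(2s)$, $H_P(x)$. As $n\to\infty$, the lower and upper limits of $v_j/\kappa_n$ are both equal to $(1+o(1))M_j$.*

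7.1. *Proof for the first three polynomials.* By (3.1) and (4.2), the coefficient of $t^j$ in $p+\lambda q$ is
$$M_j+\sum_{1\le i<j}(-1)^{j-i}\Big[\binom d{j-i}\pi(i)+\lambda\binom{d+2}{j-i}\zeta(i+1)\Big]=(1+o(1))M_j .$$
The constant term of $p+\lambda q$ is zero. By Proposition 5.2 this settles the case of $A_P$.

Write $A_P(t)=\sum\eta_it^i$ and $D_P(2s)=\sum\gamma_is^i$. By (1.2) and (1.3),
$$c_j=\sum_{i\le j}\binom{d-i}{j-i}\eta_i,\qquad \eta_j=\sum_{i\le j}\binom{d-2i}{j-i}\gamma_i .$$
Both systems are unitriangular, with entries polynomial in $d$. So each of $c_j$ and $\gamma_j$ equals $\eta_j$ plus a combination of $\eta_0,\dots,\eta_{j-1}$ whose coefficients are polynomials in $d$. Those extra terms contribute $o(1)M_j$ to the limit. ∎

7.2. *Proof for the Chow polynomial.* Call a chain of faces $F_1\subset\dots\subset F_j$ *sparse* if $\dim F_1\ge1$ and consecutive dimensions differ by at least two. Let $c_j^*$ be the number of sparse chains of $j$ faces.

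In (1.5), a chain with $m>j$ contributes nothing to the coefficient of $x^j$. A chain with $m=j$ contributes at most $1$, and exactly $1$ if it comes from a sparse chain of faces. A chain with $m<j$ contributes at most $2^{j-1}$. For $m\ge1$ there are $c_m+c_{m-1}$ chains with that value of $m$. Therefore
$$c_j^*\ \le\ v_j\ \le\ c_j+2^{j+1}\sum_{i<j}c_i .$$
By §7.1 the right-hand side, divided by $\kappa_n$, tends to $(1+o(1))M_j$. By (5.1) it remains to bound $c_j^*(K_n)$ and $c_j^*(Q_N)$ from below.

*The cubical piece.* Choose uniformly one of the $(2j-1)^\ell$ multichains of $j$ faces whose top is a given $\ell$-cube, where $\ell\ge r$. The $\ell$ coordinates behave independently, and each becomes free at any given step with probability at least $1/(2j-1)$. With probability $1-o(1)$, at least two coordinates become free at every step, and the multichain is then a sparse chain. Hence
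$$c_j^*(K_n)\ge(1-o(1))\sum_{\ell\ge r}f_\ell\,(2j-1)^\ell .$$
Since $f_\ell/\kappa_n\to0$ for $\ell<r$, relation (4.3) and Proposition 4.2 show that the last sum, divided by $\kappa_n$, tends to $\pi(j)$.

*The pyramid.* The lattice $L(Q_N)$ is the product of the face lattice of the polygon with the Boolean lattice of the $d-2$ apices. In a uniform multichain of $j$ elements of $L(Q_N)$, each apex enters at one of the $j$ steps or never enters. These $j+1$ possibilities are equally likely, and the apices are independent. With probability $1-o(1)$, uniformly in $N$, each possibility is taken by at least two apices. The multichain is then a sparse chain of faces. By Proposition 3.1,
$$c_j^*(Q_N)\ge(1-o(1))\,Z_{Q_N}(j+1)\ge(1-o(1))\,\frac N3\,\zeta(j+1).$$

With $N=\lceil3\lambda\kappa_n\rceil$, the two bounds give
$$\liminf_{n\to\infty} c_j^*(P_n^\lambda)/\kappa_n\ge(1-o(1))M_j.$$
This completes the proof of Proposition 7.1. ∎

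7.3. *The choice of $\lambda$.* Take $\lambda:=\pi(k)/\zeta(k+1)$. Then
$$M_k=2\pi(k),\qquad M_{k+1}\ge\pi(k+1),\qquad M_{k-1}\ge\lambda\,\zeta(k).$$
From the definitions of $\pi$, $\zeta$ and $\theta_k$,
$$\frac{\pi(k+1)}{\pi(k)}=\Big(\frac{k+1}k\Big)^{d-1}\theta_k^{\,r},\qquad
\frac{\zeta(k)}{\zeta(k+1)}=\Big(\frac k{k+1}\Big)^{d-1}\frac{k^2-1}{k^2+2k}.$$
Therefore
$$\frac{M_{k-1}M_{k+1}}{M_k^2}\ \ge\ \frac14\cdot\frac{k^2-1}{k^2+2k}\;\theta_k^{\,r}\ \ge\ \frac3{32}\,\theta_k^{\,r}.$$

As $3/32>1/11$, Proposition 7.1 shows that for all large $d$, and then for all large $n$, the polytope $P=P_n^\lambda$ satisfies the required inequalities for $A_P(t)$, $C_P(x)$, $D_P(2s)$ and $H_P(x)$ simultaneously. Replacing $D_P(2s)$ by $D_P(s)$ does not change the ratio $v_{k-1}v_{k+1}/v_k^2$. This proves Theorem 1.2. ∎
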